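\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thma}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\f}{\mathbf f}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\avg}{avg}

\title[The curved simplex Hilbert transform]{The curved simplex Hilbert transform in all dimensions: the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B15, 42B20, 42B25}
\keywords{simplex Hilbert transform, twisted paraproduct, variation norm}

\begin{document}

\begin{abstract}
Let $N\ge2$, $p_1,\dots,p_N\in(1,\infty)$ and $1/p=\sum 1/p_n$. We show that the simplex Hilbert transform along $t\mapsto(t,\dots,t^N)$ maps $L^{p_1}\times\dots\times L^{p_N}$ to $L^p$ if and only if $p>1/2$. The main step is to bound the anisotropic twisted paraproduct in every dimension and for all $p_n\in(1,\infty)$.
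\end{abstract}

\maketitle

\section{Introduction}
Fix $N\ge2$. For a tuple $\f=(f_1,\dots,f_N)$ of Schwartz functions on $\R^N$, the curved simplex Hilbert transform and its maximal truncation are
\begin{align*}
\mathcal T_N(\f)(x)&=\operatorname{p.v.}\int_\R\prod_{n=1}^N f_n(x+t^ne_n)\frac{dt}t,\\
\mathcal T_N^*(\f)(x)&=\sup_{0<r<R}\Big|\int_{r<|t|<R}\prod_{n=1}^N f_n(x+t^ne_n)\frac{dt}t\Big|.
\end{align*}
We determine their behavior for all exponents
\begin{equation}\label{eq:holder}
p_1,\dots,p_N\in(1,\infty),\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_N}.
\end{equation}

\begin{thma}\label{thm:main}
Assume \eqref{eq:holder}. If $p>\frac12$, then there is $C<\infty$ such that all Schwartz tuples $\f$ satisfy
\[
\|\mathcal T_N(\f)\|_p\le\|\mathcal T_N^*(\f)\|_p\le C\prod_{n=1}^N\|f_n\|_{p_n}.
\]
If $p\le\frac12$, then $\mathcal T_N$ satisfies no such bound.
\end{thma}

The closest earlier results are those of Christ, Durcik and Roos \cite{CDR21}, who bounded $\mathcal T_2$ for $1\le p<2$, and of Durcik, Fraccaroli and Roos \cite{DFR26}, who bounded $\mathcal T_3$ for $1<p<\frac43$ and $p_1,p_2,p_3\in(1,4)$. To our knowledge no estimate was available for $N\ge4$.

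For the analogous operator on functions of one variable, with integrand $\prod f_n(x+t^n)$, Guo, Li and Zhan \cite{GLZ26} obtained the range $p>\frac12$, together with counterexamples for certain exponents with $p<\frac12$. For the flat triangular Hilbert transform, an $L^3\times L^3\to L^{3/2}$ bound appears in a recent preprint of OpenAI \cite{OAI26}. We do not use either result.

We keep the overall scheme of \cite{CDR21,DFR26}. The positive part of Theorem~\ref{thm:main} is proved in three steps.

{\em 1. Reduction (\S\ref{sec:reduction}).} We split the operator according to the number of inputs that oscillate rapidly at a given scale. If there is at most one, we obtain a twisted paraproduct. If there are at least two, the scales can be summed absolutely.

{\em 2. Single-scale inequalities (\S\ref{sec:single}).} Decay in the frequency comes from the smoothing inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW24}, as in \cite{DFR26}. To reach every $p>\frac12$ we add an incidence estimate.

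{\em 3. Anisotropic twisted paraproducts (\S\ref{sec:twisted}).} These are responsible for the upper bounds on $p$ and $p_n$ in \cite{CDR21,DFR26}, and for the restriction to $N\le3$. We bound them for all exponents \eqref{eq:holder}.

The negative part is proved in \S\ref{sec:sharp}.

\subsection{Single-scale inequalities}
Throughout, $I=\{t:\frac14\le|t|\le4\}$. For nonempty $H\subseteq\{1,\dots,N\}$ let
\[
\mathcal A_H(\f)(x)=\int_I\prod_{n\in H}|f_n(x+t^ne_n)|\,dt .
\]
\begin{thma}\label{thm:single}
If $p_n\in(1,\infty)$ for $n\in H$ and $1/p=\sum_{n\in H}1/p_n<2$, then
\[
\|\mathcal A_H(\f)\|_p\le C\prod_{n\in H}\|f_n\|_{p_n}.
\]
\end{thma}
For $p\ge1$ this is immediate from the inequalities of Minkowski and H\"older. For $p<1$ it depends on curvature.

\subsection{Anisotropic twisted paraproduct}
Fix positive integers $\alpha_1,\dots,\alpha_N$. Suppose that the Fourier transform of $K\in\mathcal S'(\R^N)$ is a bounded function, smooth away from the origin, with
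\begin{equation}\label{eq:symbol}
|\partial^\beta\widehat K(\xi)|\le C_\beta\Big(\sum_{n=1}^N|\xi_n|^{1/\alpha_n}\Big)^{-\alpha\cdot\beta}
\end{equation}
for all multi-indices $\beta$. For such $K$, and for $\kappa\in\mathcal S(\R^N)$ and $j\in\Z$, put
\begin{align*}
\Gamma_N(\f)(x)&=\int_{\R^N}K(t)\prod_{n=1}^Nf_n(x+t_ne_n)\,dt,\\
\Gamma^\kappa_j(\f)(x)&=\int_{\R^N}\kappa(t)\prod_{n=1}^Nf_n(x+2^{-\alpha_nj}t_ne_n)\,dt.
\end{align*}

\begin{thma}\label{thm:twist}
Assume \eqref{eq:holder}. Then $\|\Gamma_N(\f)\|_p\le C\prod_n\|f_n\|_{p_n}$ for all Schwartz tuples $\f$. Moreover, if $(\kappa_j)_{j\in\Z}$ is bounded in $\mathcal S(\R^N)$ and $\int\kappa_j=0$ for all $j$, then
\begin{equation}\label{eq:twistmax}
\Big\|\sup_{a<b}\Big|\sum_{a\le j<b}\Gamma_j^{\kappa_j}(\f)\Big|\Big\|_p\le C\prod_{n=1}^N\|f_n\|_{p_n}.
\end{equation}
\end{thma}

The operator $\Gamma_2$ arose in the work of Demeter and Thiele \cite{DT10}. Kova\v c \cite{Kov12} bounded it for $p<2$, and the anisotropic version is in \cite{CDR21}. The range $p\ge2$ was left open; see \cite{LS26} for a recent result limited by this gap. For $N=3$, bounds are proved in \cite{DFR26} in the range quoted above.

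We deduce Theorem~\ref{thm:twist}, for every $N$, from a statement in two dimensions. Let $\E_k^{(n)}$ denote averaging in $x_n$ over dyadic intervals of length $2^{-\alpha_nk}$. For $f,g$ on $\R^2$ set $F_k=\E_k^{(1)}f$, $G_k=\E_k^{(2)}g$, and define the \emph{area}
\[
\A_{f,g}(s,t)=\sum_{s\le k<t}(F_k-F_s)(G_{k+1}-G_k),\qquad s\le t.
\]
For a function $A$ of pairs of integers, let
\[
V^\rho(A)=\sup_{t_0<t_1<\dots<t_l}\Big(\sum_{i=1}^l|A(t_{i-1},t_i)|^\rho\Big)^{1/\rho}.
\]
When $A$ depends on a point, the supremum is taken separately at each point.

\begin{thma}\label{thm:area}
Let $\rho>1$, $p_1,p_2\in(1,\infty)$ and $1/p=1/p_1+1/p_2$. Then
\[
\|V^\rho(\A_{f,g})\|_p\le C\|f\|_{p_1}\|g\|_{p_2}.
\]
\end{thma}

For two martingales in the \emph{same} filtration, such estimates are due to Do, Muscalu and Thiele \cite{DMT12} and to Kova\v c and Zorin-Kranich \cite{KZ19}. Here the filtrations differ, and the area is in general a martingale for neither. The step from Theorem~\ref{thm:area} to Theorem~\ref{thm:twist} uses the principle from Lyons' rough path theory \cite{Lyo98} that areas control all higher iterated sums.

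\subsection*{Notation and standard tools}
We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $N$, the exponents and other fixed parameters. For a sequence $X$ we put $dX_k=X_{k+1}-X_k$, and $V^r(X)$ is the variation of $(s,t)\mapsto X_t-X_s$. The notation $V^r(\,\cdot\,;s,t)$ restricts the points $t_i$ to $[s,t]$. Estimates in one or two variables are transferred to $\R^N$ by Fubini's theorem and H\"older's inequality. Estimates for a dense class of functions are extended by Fatou's lemma.

We use the following known results, in which $1<q<\infty$.

(T1) \emph{Interpolation} \cite{GLLZ12}. Suppose that a multi-sublinear operator satisfies $\|T(\one_{E_1},\dots,\one_{E_d})\|_{p,\infty}\lesssim\prod|E_n|^{1/p_n}$, with $1/p=\sum1/p_n$, for all $(1/p_n)_n$ in an open subset of $(0,1)^d$. Then the strong type bound holds at each point of that set. Its constant is at most a multiple of the largest restricted weak type constant at the vertices of a small simplex around the point.

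(T2) \emph{Martingale inequalities.} If $X_k=\E_k^{(n)}f$ and $r>2$, then $\sup_k|X_k|$, $(\sum_k|dX_k|^2)^{1/2}$ and $V^r(X)$ have $L^q$ norm $\lesssim\|f\|_q$. These are the inequalities of Doob, Burkholder and L\'epingle \cite{Lep76}.

(T3) \emph{Multipliers.} If $|m_k(\xi)|+|\xi m_k'(\xi)|\le\min(2^{-\alpha_nk}|\xi|,2^{\alpha_nk}|\xi|^{-1})$ on $\R\setminus\{0\}$, then $(\sum_k|m_k(D)f|^2)^{1/2}$ and all finite sums $\sum_km_k(D)f$ have $L^q$ norm $\lesssim\|f\|_q$. This follows from Mikhlin's theorem and Khintchine's inequality.

(T4) \emph{The Jones--Seeger--Wright square function} \cite{JSW08}; see also \cite{Kov12}. If $\varphi\in\mathcal S(\R)$ and $\varphi(0)=1$, then $(\sum_k|\varphi(2^{-\alpha_nk}D_n)f-\E_k^{(n)}f|^2)^{1/2}$ has $L^q$ norm $\lesssim\|f\|_q$.

\section{Reduction}\label{sec:reduction}
Here we derive the positive part of Theorem~\ref{thm:main} from Theorems~\ref{thm:single} and~\ref{thm:twist} and the smoothing inequality, Lemma~\ref{lem:smoothing}. In this section $\alpha_n=n$, and \eqref{eq:holder} holds with $p>\frac12$.

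\subsection{Littlewood--Paley decompositions}
Choose a smooth even $\varphi$ with $\one_{[-1,1]}\le\varphi\le\one_{[-2,2]}$. Put $\psi=\varphi-\varphi(2\,\cdot)$, $\psi_0=\varphi$, and $\psi_l=\psi(2^{-l}\cdot)$ for $l\ge1$, so that $\sum_{l\ge0}\psi_l=1$. Let $\Delta^{(n)}_{j,l}$ be the operator with multiplier $\psi_l(2^{-nj}\xi_n)$. For $k\in\mathbb N_0^N$ write $\Delta_{j,k}\f=(\Delta^{(n)}_{j,k_n}f_n)_n$ and $|k|=\max_nk_n$.

For smooth $\chi$ supported in $I$, let
\[
T_j^\chi(\f)(x)=\int\prod_{n=1}^Nf_n(x+(2^{-j}t)^ne_n)\chi(t)\,dt.
\]
Take $\chi_0(t)=\psi(t)/t$, and take $\chi_1\ge\one_{\{1\le|t|\le2\}}$. If $2^{-a}\le R<2^{1-a}$, then $\one_{|t|<R}$ and $\varphi(2^at)$ differ only for $2^{-a}\le|t|\le2^{1-a}$. Hence
\begin{equation}\label{eq:trunc}
\mathcal T_N^*(\f)\le\sup_{a<b}\Big|\sum_{a\le j<b}T_j^{\chi_0}(\f)\Big|+2\sup_jT_j^{\chi_1}(|f_1|,\dots,|f_N|).
\end{equation}
Let $\mathfrak F_{\mathrm L}$ consist of those $k\in\mathbb N_0^N$ with at most one nonzero entry, and let $\mathfrak F_{\mathrm H}$ be its complement. For bounded Lipschitz inputs, such as those in \eqref{eq:trunc}, we have the absolutely convergent expansion
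\begin{equation}\label{eq:split}
T_j^\chi(\f)=\sum_{k\in\mathfrak F_{\mathrm L}}T_j^\chi(\Delta_{j,k}\f)+\sum_{k\in\mathfrak F_{\mathrm H}}T_j^\chi(\Delta_{j,k}\f).
\end{equation}

\subsection{Low frequencies}
The first sum in \eqref{eq:split} equals $\Gamma_j^\kappa(\f)$, where
\[
\widehat\kappa(\xi)=\Theta(\xi)\int e^{-2\pi i\sum_n\xi_nt^n}\chi(t)\,dt,\qquad
\Theta(\xi)=\sum_{k\in\mathfrak F_{\mathrm L}}\prod_n\psi_{k_n}(\xi_n).
\]
All derivatives of $\Theta$ are bounded, and on its support at most one coordinate exceeds $2$ in modulus. For large $\xi$ in that support, the $t$-derivative of the phase is therefore $\gtrsim|\xi|$ on $I$. Integration by parts shows that $\kappa$ is a Schwartz function, and clearly $\int\kappa=\int\chi$.

Since $\int\chi_0=0$, the contribution to the first term of \eqref{eq:trunc} is controlled by \eqref{eq:twistmax}. For the second term we use $|\kappa(t)|\lesssim\prod(1+|t_n|)^{-2}$. This bounds $\sup_j|\Gamma_j^\kappa|$ by a product of one-variable Hardy--Littlewood maximal functions.

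\subsection{High frequencies}
For $k\in\mathfrak F_{\mathrm H}$ let $W_k(\f)=\sum_j|T_j^\chi(\Delta_{j,k}\f)|$. Since $\|\cdot\|_p^{\min(p,1)}$ is subadditive, it remains to find $\delta>0$ with
\begin{equation}\label{eq:high}
\|W_k(\f)\|_p\lesssim2^{-\delta|k|}\prod_n\|f_n\|_{p_n}.
\end{equation}
This follows from two lemmas.

\begin{lemma}\label{lem:gain}
There is $\delta>0$ such that for $k\in\mathfrak F_{\mathrm H}$, $H=\{n:k_n>0\}$ and $d=|H|$,
\[
\|W_k(\f)\|_1\lesssim2^{-\delta|k|}\prod_{n\in H}\|f_n\|_d\prod_{n\notin H}\|f_n\|_\infty.
\]
\end{lemma}

\begin{lemma}\label{lem:loss}
For all exponents \eqref{eq:holder} with $p>\frac12$ and all $k\in\mathfrak F_{\mathrm H}$,
\[
\|W_k(\f)\|_{p,\infty}\lesssim|k|^C\prod_n\|f_n\|_{p_n}.
\]
\end{lemma}

Indeed, the set $\{\theta\in(0,1)^N:\sum\theta_n<2\}$ is open. Each of its points is thus a proper convex combination of $d^{-1}\one_H$ and another of its points. The corresponding geometric mean of the two lemmas, applied to indicator functions, is a restricted weak type bound with exponential decay in $|k|$. Now (T1) gives \eqref{eq:high}.

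\begin{proof}[Proof of Lemma \ref{lem:gain}]
We may assume that $f_n$ is Schwartz for $n\in H$. Writing out the convolutions for $n\notin H$ expresses $T_0^\chi(\Delta_{0,k}\f)(x)$ as
\[
\int_{\R^{N-d}}\prod_{n\notin H}f_n(x+u_ne_n)\Big(\int\prod_{n\in H}\Delta_{0,k_n}^{(n)}f_n(x+t^ne_n)\chi_u(t)\,dt\Big)du.
\]
Here $\chi_u(t)=\chi(t)\prod_{n\notin H}\check\varphi(t^n-u_n)$, so $\int\|\chi_u'\|_1\,du<\infty$. Apply Lemma~\ref{lem:smoothing} with $\lambda=2^{|k|-1}$ in the variables indexed by $H$, and H\"older's inequality in the others. After rescaling we get
\[
\|T_j^\chi(\Delta_{j,k}\f)\|_1\lesssim2^{-\delta|k|}\prod_{n\in H}\|\Delta^{(n)}_{j,k_n}f_n\|_d\prod_{n\notin H}\|f_n\|_\infty.
\]
Now sum in $j$ by H\"older's inequality. Since $d\ge2$, the Littlewood--Paley inequality gives $\sum_j\|\Delta_{j,l}^{(n)}f\|_d^d\lesssim\|f\|_d^d$ uniformly in $l\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loss}]
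We have $W_k\lesssim\widetilde W_k$, where
\[
\widetilde W_k(\f)(x)=\sum_j\int_I\prod_n|\Delta^{(n)}_{j,k_n}f_n(x+(2^{-j}t)^ne_n)|\,dt.
\]

\emph{The case $p\ge1$.} We use the standard shifted square function bound
\begin{equation}\label{eq:shift}
\Big\|\Big(\sum_j|\Delta^{(n)}_{j,l}f(\cdot+2^{-nj}se_n)|^2\Big)^{1/2}\Big\|_q\lesssim l\|f\|_q
\end{equation}
for $l\ge1$, $|s|\le4^N$ and $1<q<\infty$. For $q=2$ it follows from Plancherel's theorem. The $j$-th kernel is $K_j(z)=\lambda_j\check\psi(\lambda_jz+2^ls)$ with $\lambda_j=2^{nj+l}$, and
\[
\sum_j\int_{|z|>2|y|}|K_j(z-y)-K_j(z)|\,dz\lesssim\sum_j\min\Big(1,\lambda_j|y|,\frac{2^l}{\lambda_j|y|}\Big)\lesssim l.
\]
So vector-valued Calder\'on--Zygmund theory gives \eqref{eq:shift}.

Take the $t$-integral in $\widetilde W_k$ out of the $L^p$ norm. The factors with $k_n=0$ are dominated by Hardy--Littlewood maximal functions. There are at least two other factors, so the sum in $j$ of their product is at most the product of their square functions. Thus
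\begin{equation}\label{eq:banach}
\|\widetilde W_k(\f)\|_p\lesssim|k|^N\prod_n\|f_n\|_{p_n}\qquad(p\ge1).
\end{equation}

\emph{The case $\frac12<p<1$.} By homogeneity in each input, it suffices to assume $\|f_n\|_{p_n}^{p_n}=m$ for all $n$ and to show that $|\{\widetilde W_k(\f)>1\}|\lesssim|k|^Cm$.

We use a fiberwise Calder\'on--Zygmund decomposition, a device of Bernicot \cite{Ber12}. On each line parallel to $e_n$, select the maximal dyadic intervals $J$ on which the average of $|f_n|^{p_n}$ exceeds $1$. Then $f_n=g_n+\sum_Jb_J$, where $\|g_n\|_\infty\le2$ and $\|g_n\|_{p_n}^{p_n}\le m$. Each $b_J$ is supported in $J$, has mean zero, and satisfies $\int|b_J|^r\lesssim|J|$ for $1\le r\le p_n$. Let $\Omega$ be the union of the concentric dilates $(3+2\cdot4^N)J$ over all $n$, all lines and all $J$. Then $|\Omega|\lesssim m$.

If $x\notin\Omega$, $t\in I$ and $|J|\ge2^{-nj}$, then $x+(2^{-j}t)^ne_n\notin3J$. So off $\Omega$ we may replace $\Delta^{(n)}_{j,k_n}\sum_Jb_J$ by
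\[
\beta_{n,j}=\sum_{|J|<2^{-nj}}\Delta^{(n)}_{j,k_n}b_J+\sum_{|J|\ge2^{-nj}}\one_{(3J)^c}\Delta^{(n)}_{j,k_n}b_J.
\]
We claim that
\begin{equation}\label{eq:beta}
\sum_j\|\beta_{n,j}\|_r^r\lesssim|k|m,\qquad1\le r\le p_n.
\end{equation}
Fix a line and put $\ell=2^{-nj-k_n}$. The intervals with $\ell\le|J|<2^{-nj}$ contribute to $\|\beta_{n,j}\|_r^r$ at most a multiple of their total length, and each $J$ is of this kind for at most $k_n$ values of $j$. Every other term of $\beta_{n,j}(z)$ is
\[
\lesssim\min\Big(\frac{|J|}\ell,\frac\ell{|J|}\Big)\int_J\ell^{-1}(1+|z-u|/\ell)^{-2}\,du.
\]
For $|J|<\ell$ this follows from the cancellation of $b_J$, and for $|J|\ge2^{-nj}$ from the decay of the kernel. The sum of these terms over $J$ is $O(1)$ pointwise, and its $L^1$ norms sum in $j$ to $O(\sum_J|J|)$. Integrating over the lines proves \eqref{eq:beta}.

Let $\mathcal A_{B,j}$ be $\mathcal A_B$ with $(2^{-j}t)^n$ in place of $t^n$. Since the $g_n$ are bounded by $2$, off $\Omega$ we have
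\[
\widetilde W_k(\f)\lesssim\widetilde W_k(\mathbf g)+\sum_{\emptyset\ne B\subseteq\{1,\dots,N\}}\ \sum_j\mathcal A_{B,j}\big((\beta_{n,j})_{n\in B}\big).
\]
By \eqref{eq:banach} with exponents $2p_n$, we have $\|\widetilde W_k(\mathbf g)\|_{2p}^{2p}\lesssim|k|^Cm$.

Now fix $B$. If $\sum_{n\in B}1/p_n\ge1$, put $r_n=p_n$. Otherwise choose $r_n\in[1,p_n]$ with $\sum_{n\in B}1/r_n=1$. Let $1/r=\sum_{n\in B}1/r_n$, so that $\frac12<r\le1$. Then $\mathcal A_{B,j}$ maps $\prod_{n\in B}L^{r_n}$ to $L^r$ uniformly in $j$. In the first case this is Theorem~\ref{thm:single}, rescaled, and in the second it is H\"older's inequality. By subadditivity of $\|\cdot\|_r^r$, H\"older's inequality in $j$, and \eqref{eq:beta},
\[
\Big\|\sum_j\mathcal A_{B,j}\big((\beta_{n,j})_{n\in B}\big)\Big\|_r^r\lesssim\prod_{n\in B}\Big(\sum_j\|\beta_{n,j}\|_{r_n}^{r_n}\Big)^{r/r_n}\lesssim|k|m.
\]
Chebyshev's inequality completes the proof.
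\end{proof}

\section{Single-scale inequalities}\label{sec:single}

\subsection{Smoothing}
Let $H$ be a set of $d\ge2$ positive integers. We quote the following case of the real-variable smoothing inequality in \cite[Theorem 6.1]{KMPWW24}.

\begin{theorem}[Kosz--Mirek--Peluse--Wan--Wright]\label{thm:K}
There is $\delta>0$ with the following property. Let $R\ge1$, and let $F_n\in\mathcal S(\R^H)$ for $n\in H$. If $\widehat{F_h}$ vanishes on $\{|\xi_h|\le R^{1-h}\}$ for some $h\in H$, then
\[
\Big\|\frac1R\int_0^R\prod_{n\in H}F_n(\cdot+s^ne_n)\,ds\Big\|_1\lesssim R^{-\delta}\prod_{n\in H}\|F_n\|_d.
\]
\end{theorem}

A cutoff can be inserted as in \cite[\S3]{DFR26}.

\begin{lemma}\label{lem:smoothing}
Let $\chi\in C^1(\R)$ be supported in $I$, let $\lambda\ge1$, and let $f_n\in\mathcal S(\R^H)$. If $\widehat{f_h}$ vanishes on $\{|\xi_h|\le\lambda\}$ for some $h\in H$, then
\[
\Big\|\int\prod_{n\in H}f_n(\cdot+t^ne_n)\chi(t)\,dt\Big\|_1\lesssim\|\chi'\|_1\lambda^{-\delta}\prod_{n\in H}\|f_n\|_d.
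\]
\end{lemma}

\begin{proof}
After an integration by parts it suffices to bound $\int_0^\tau\prod f_n(\cdot+t^ne_n)\,dt$ uniformly for $\tau\in I$. Put $R=\lambda|\tau|^h$. If $R<1$, then $\lambda\lesssim1$ and H\"older's inequality suffices. Otherwise substitute $t=\tau s/R$ and $x_n=(\tau/R)^ny_n$, and apply Theorem~\ref{thm:K}.
\end{proof}

\subsection{An incidence estimate}
Let $\alpha_1\ne\alpha_2$ be positive integers, and let
\[
\mathbf A(f,g)(x,y)=\int_If(x+t^{\alpha_1},y)g(x,y+t^{\alpha_2})\,dt.
\]
The next proof counts incidences one frequency scale at a time, in the spirit of the high-low method of Guth, Solomon and Wang \cite{GSW19}.

\begin{lemma}\label{lem:incidence}
For $\varepsilon,\lambda>0$ and $A,B\subset\R^2$ of finite measure,
\[
|\{\mathbf A(\one_A,\one_B)>\lambda\}|\lesssim_\varepsilon\lambda^{-1/2-\varepsilon}(|A||B|)^{1/2}.
\]
\end{lemma}

\begin{proof}
The set is empty if $\lambda\ge|I|$, and its measure is always $\lesssim\lambda^{-1}\min(|A|,|B|)$. So assume $\lambda<\frac12$. Fix an integer $M>1/\varepsilon$, and let $L=\lceil M^{-1}\log_2(1/\lambda)\rceil$ and $r_i=2^{-iL}$. Then $r_M\le\lambda$ and $2^L\le2\lambda^{-\varepsilon}$. Let $\mathsf E_i$ denote averaging over dyadic squares of side $r_i$.

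Choose $\zeta\in C_c^\infty(\R\setminus\{0\})$, nonnegative and equal to $1$ near $I$, and put
\[
\mathcal I(f,g)=\iiint f(x+t^{\alpha_1},y)g(x,y+t^{\alpha_2})\zeta(t)\,dt\,dx\,dy=\int f\,(g*\sigma).
\]
Here $\sigma$ is a smooth measure on the curve $(t^{\alpha_1},-t^{\alpha_2})$. Its curvature does not vanish for $t\ne0$, so $|\widehat\sigma(\xi)|\lesssim(1+|\xi|)^{-1/2}$. If $h$ has mean zero on each dyadic square of side $r$, then Poincar\'e's inequality gives $\|h\|_{H^{-1}}\lesssim r\|h\|_2$, and hence $\|h\|_{H^{-1/2}}\lesssim r^{1/2}\|h\|_2$. Apply this to the two terms on the right of
\[
\mathcal I(\mathsf E_if,\mathsf E_ig)-\mathcal I(\mathsf E_{i-1}f,\mathsf E_{i-1}g)=\mathcal I((\mathsf E_i-\mathsf E_{i-1})f,\mathsf E_ig)+\mathcal I(\mathsf E_{i-1}f,(\mathsf E_i-\mathsf E_{i-1})g).
\]
Summing in $i$ gives
\begin{equation}\label{eq:highlow}
|\mathcal I(f,g)|\lesssim2^{L/2}\sum_{i\ge0}r_i^{1/2}\|\mathsf E_if\|_2\|\mathsf E_ig\|_2.
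\end{equation}

For $z\in A$ and $0\le i<M$, let $a_i(z)$ be the least element of $\{\lambda,2\lambda,4\lambda,\dots\}$ that is at least $\mathsf E_i\one_A(z)$. Note that $a_i<2$. Partition $A$ according to the values of $(a_i)_{i<M}$. Partition $B$ in the same way, with values $(b_i)_{i<M}$. The number of pairs of pieces is at most $P=(2+\log_2(1/\lambda))^{2M}$. It suffices to show that each pair $A',B'$ satisfies
\begin{equation}\label{eq:pair}
|\{\mathbf A(\one_{A'},\one_{B'})>\lambda/P\}|\lesssim P\,2^{L/2}\lambda^{-1/2}(|A||B|)^{1/2},
\end{equation}
since $P^22^{L/2}\lesssim\lambda^{-\varepsilon}$. Choose $j<M$ so that $r_ja_jb_j$ is maximal.

Suppose first that $r_ja_jb_j\le2\lambda$. We have $\|\mathsf E_i\one_{A'}\|_2^2\le a_i|A|$ for $i<M$ and $\|\mathsf E_i\one_{A'}\|_2^2\le|A|$ for all $i$, and likewise for $B'$. Since $r_M\le\lambda$, \eqref{eq:highlow} gives $\mathcal I(\one_{A'},\one_{B'})\lesssim2^{L/2}(\lambda|A||B|)^{1/2}$. Chebyshev's inequality yields \eqref{eq:pair}.

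Now suppose that $r_ja_jb_j>2\lambda$. Then $a_j,b_j>\lambda$. Let $A''$ be the union of the dyadic squares of side $r_j$ that meet $A'$. Then $\one_{A''}\le(2/a_j)\mathsf E_j\one_A$. It follows that $|A''|\le2|A|/a_j$, and that $\mathsf E_i\one_{A''}\le2a_i/a_j$ for $i\le j$. Thus
\begin{equation}\label{eq:thick}
\|\mathsf E_i\one_{A''}\|_2^2\lesssim a_{\min(i,j)}\,a_j^{-2}|A|\qquad(i\ge0).
\end{equation}
Any translate of a dyadic square is covered by four dyadic squares of the same size. So \eqref{eq:thick} also holds for $A^*=A''+\{0,\pm r_je_1\}$. Define $B^*$ in the same way, using $e_2$. By \eqref{eq:highlow} and the maximality of $j$,
\[
\mathcal I(\one_{A^*},\one_{B^*})\lesssim2^{L/2}\frac{(r_ja_jb_j|A||B|)^{1/2}}{a_jb_j}\le2^{L/2}r_j\lambda^{-1/2}(|A||B|)^{1/2}.
\]
If $\mathbf A(\one_{A'},\one_{B'})(z)>0$, then $z+t^{\alpha_1}e_1\in A'$ and $z+t^{\alpha_2}e_2\in B'$ for some $t\in I$. When $t$ is changed by a small multiple of $r_j$, these points remain in $A^*$ and $B^*$. Hence
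\[
r_j\,|\{\mathbf A(\one_{A'},\one_{B'})>0\}|\lesssim\mathcal I(\one_{A^*},\one_{B^*}),
\]
and \eqref{eq:pair} follows again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:single}]
Let $f_n=\one_{E_n}$ and $E=\{\mathcal A_H(\f)>\lambda\}$, where we may assume $\lambda<|I|$. For each $S\subseteq H$ with one or two elements,
\begin{equation}\label{eq:S}
|E|^{|S|}\lesssim\lambda^{-1-2\varepsilon}\prod_{n\in S}|E_n|.
\end{equation}
Indeed, $\mathcal A_H(\f)\le\mathcal A_S(\f)$. For $|S|=1$ use Chebyshev's inequality. For $|S|=2$ use Lemma~\ref{lem:incidence} in the variables indexed by $S$ and the Cauchy--Schwarz inequality in the others.

The vertices of the polytope $\{\theta\in[0,1]^H:\sum\theta_n\le2\}$ are $0$ and the vectors $\one_S$. Its interior point $(1/p_n)_{n\in H}$ can thus be written as $\sum_S\mu_S\one_S$ with $\mu_S\ge0$ and $\sum_S\mu_S<1$. Raise \eqref{eq:S} to the power $\mu_S$ and multiply over $S$. For small $\varepsilon$ this gives $\lambda|E|^{1/p}\lesssim\prod|E_n|^{1/p_n}$. Now apply (T1).
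\end{proof}

\section{Anisotropic twisted paraproduct}\label{sec:twisted}
We first deduce Theorem~\ref{thm:twist} from Theorem~\ref{thm:area}, in \S\ref{sec:sewing} and \S\ref{sec:transfer}. Theorem~\ref{thm:area} is then proved in \S\ref{sec:energy}--\S\ref{sec:finish}.

The idea of the latter proof is to write $F=Z+Y$, where $Z$ changes only when $F$ has moved by more than $\eta$, and $|Y|\le\eta$. Young's inequality handles $Z$ with a loss of $\eta^{-\varepsilon}$. For $Y$ we use a telescoping argument based on the box forms of Kova\v c \cite{Kov12}. In \cite{Kov12,CDR21,DFR26} such forms bound the main term, which restricts the exponents. Here they bound only an error term that carries a factor $\eta$, and a small choice of $\eta$ absorbs their cost.

\subsection{From areas to martingale paraproducts}\label{sec:sewing}
Call $\omega\ge0$ \emph{superadditive} if $\omega(s,u)+\omega(u,t)\le\omega(s,t)$ for $s\le u\le t$. An example is $V^r(\,\cdot\,;s,t)^r$. The following sewing lemma goes back to Young \cite{You36}.

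\begin{lemma}\label{lem:sewing}
Let $\omega$ be superadditive and $\vartheta>1$. Suppose that
\[
|\Xi(s,t)-\Xi(s,u)-\Xi(u,t)|\le\omega(s,t)^\vartheta
\]
for integers $s<u<t$. Then $|\sum_{s\le k<t}\Xi(k,k+1)-\Xi(s,t)|\lesssim_\vartheta\omega(s,t)^\vartheta$ for $s<t$.
\end{lemma}

\begin{proof}
A partition of $[s,t]$ with $l\ge1$ interior points has one, say $t_i$, with $\omega(t_{i-1},t_{i+1})\le2\omega(s,t)/l$. Removing it changes the sum of $\Xi$ over the partition by at most $(2\omega(s,t)/l)^\vartheta$. Start from the finest partition and remove all interior points in this way.
\end{proof}

Put $X_k^n=\E_k^{(n)}f_n$ and $\Pi_k=\prod_{n<N}X_k^n$.

\begin{prop}\label{prop:mart}
Assume \eqref{eq:holder}. Then
\[
\Big\|\sup_{a<b}\Big|\sum_{a\le k<b}\Pi_k\,dX_k^N\Big|\Big\|_p\lesssim\prod_{n=1}^N\|f_n\|_{p_n}.
\]
\end{prop}

\begin{proof}
Let $r=\frac52$ and $\lambda_n=\sup_k|X_k^n|+V^r(X^n)$. For $n<N$ let
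\[
A^n(s,t)=\sum_{s\le k<t}(X^n_k-X^n_s)\,dX_k^N .
\]
By (T2), H\"older's inequality, and Theorem~\ref{thm:area} in the variables $(x_n,x_N)$, it suffices to prove the pointwise bound
\begin{equation}\label{eq:rough}
\Big|\sum_{a\le k<b}\Pi_k\,dX_k^N\Big|\lesssim\prod_{n=1}^N\lambda_n+\sum_{n<N}V^{r/2}(A^n)\prod_{l\ne n,N}\lambda_l.
\end{equation}
By homogeneity assume that all $\lambda_n=1$, and call the right side $\Lambda$. Let $\Pi_k^n=\prod_{l\ne n,N}X_k^l$ and
\[
\Xi(s,t)=\Pi_s(X_t^N-X_s^N)+\sum_{n<N}\Pi_s^nA^n(s,t).
\]
Then $\Xi(k,k+1)=\Pi_k\,dX_k^N$ and $|\Xi|\lesssim\Lambda$. From the identity
\[
A^n(s,t)=A^n(s,u)+A^n(u,t)+(X_u^n-X_s^n)(X_t^N-X_u^N)
\]
we see that $\Xi(s,u)+\Xi(u,t)-\Xi(s,t)$ equals
\[
\Big(\Pi_u-\Pi_s-\sum_{n<N}\Pi_s^n(X_u^n-X_s^n)\Big)(X_t^N-X_u^N)+\sum_{n<N}(\Pi_u^n-\Pi_s^n)A^n(u,t).
\]
The first bracket is $O(\max_n|X_u^n-X_s^n|^2)$. So the whole expression is $O(\Lambda\,\omega(s,t)^{3/r})$, where
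\[
\omega(s,t)=\sum_{n\le N}V^r(X^n;s,t)^r+\sum_{n<N}\big(V^{r/2}(A^n;s,t)/\Lambda\big)^{r/2}\le2N.
\]
Since $3/r>1$, Lemma~\ref{lem:sewing} gives \eqref{eq:rough}.
\end{proof}

\subsection{From martingales to smooth kernels}\label{sec:transfer}
The use of (T4) in this step follows \cite{Kov12}.

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Given $K$, define $\kappa_j$ by
\[
\widehat{\kappa_j}(\xi)=\widehat K(2^{\alpha_1j}\xi_1,\dots,2^{\alpha_Nj}\xi_N)\Big(\prod_n\varphi(\xi_n)-\prod_n\varphi(2^{\alpha_n}\xi_n)\Big).
\]
By \eqref{eq:symbol} this is a bounded family of Schwartz functions with integral zero, and $\sum_{|j|\le l}\Gamma_j^{\kappa_j}(\f)\to\Gamma_N(\f)$ pointwise. So it suffices to prove \eqref{eq:twistmax}. By monotone convergence we may assume that only finitely many $\kappa_j$ are nonzero.

Expand $\kappa_j=\sum_{\nu\in\mathbb N_0^N}c_{j,\nu}h_{\nu_1}\otimes\dots\otimes h_{\nu_N}$ in Hermite functions. Then $\sup_j|c_{j,\nu}|$ decays faster than any power of $|\nu|$, while each Schwartz seminorm of $h_l$ grows polynomially in $l$. Put $a_l=\int h_l$, and define $R_j^{n,l}$ by
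\[
\int h_l(t)f_n(x+2^{-\alpha_nj}te_n)\,dt=a_lX_j^n(x)+R_j^{n,l}(x).
\]
Applying (T3) to the kernel $h_l-a_l\check\varphi$ and (T4) to the remainder, we obtain
\[
\Big\|\Big(\sum_j|R_j^{n,l}|^2\Big)^{1/2}\Big\|_{p_n}\lesssim(1+l)^C\|f_n\|_{p_n}.
\]
Now multiply out
\[
\Gamma_j^{\kappa_j}(\f)=\sum_\nu c_{j,\nu}\prod_n(a_{\nu_n}X_j^n+R_j^{n,\nu_n}).
\]
The terms without a factor $R$ add up to $(\int\kappa_j)\prod_nX_j^n=0$. The terms with at least two such factors can be summed absolutely in $j$ using square and maximal functions, and then in $\nu$ using the decay of the coefficients.

There remain the terms with exactly one factor $R$. By symmetry let its index be $N$. These terms add up to $\Pi_ju_j$, where
\[
u_j=\mu_j(2^{-\alpha_Nj}D_N)f_N,\qquad\mu_j(\xi)=\widehat{\kappa_j}(-\xi e_N).
\]
The $\mu_j$ form a bounded family of Schwartz functions that vanish at $0$. So $g=\sum_ju_j$ satisfies $\|g\|_{p_N}\lesssim\|f_N\|_{p_N}$ by (T3). Let $G_k=\E_k^{(N)}g$ and $D_k'=\sum_{j<k}u_j-G_k$. The function $\sum_{j<k}u_j-\varphi(2^{-\alpha_Nk}D_N)g$ is obtained from $f_N$ by the multiplier
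\[
(1-\varphi(2^{-\alpha_Nk}\xi))\sum_{j<k}\mu_j(2^{-\alpha_Nj}\xi)-\varphi(2^{-\alpha_Nk}\xi)\sum_{j\ge k}\mu_j(2^{-\alpha_Nj}\xi),
\]
which satisfies the hypothesis of (T3) up to a constant. Together with (T4) for $g$, this shows that $\|(\sum_k|D_k'|^2)^{1/2}\|_{p_N}\lesssim\|f_N\|_{p_N}$.

Finally, $u_k=dG_k+dD_k'$. Proposition~\ref{prop:mart} bounds the partial sums of $\Pi_k\,dG_k$. Summation by parts gives
\[
\Big|\sum_{a\le k<b}\Pi_k\,dD_k'\Big|\lesssim\Big(\sup_k|\Pi_k|+\Big(\sum_k|d\Pi_k|^2\Big)^{1/2}\Big)\Big(\sum_k|D_k'|^2\Big)^{1/2}.
\]
Since $|d\Pi_k|\le\sum_{n<N}|dX_k^n|\prod_{l\ne n,N}\sup_i|X_i^l|$, (T2) and H\"older's inequality complete the proof.
\end{proof}

\subsection{Box forms and an energy inequality}\label{sec:energy}
We turn to Theorem~\ref{thm:area}. Write $(x,y)$ for points of $\R^2$, and put $P_k=\E_k^{(1)}$ and $Q_k=\E_k^{(2)}$. By monotone convergence and dilation we may restrict all indices to $0\le k\le k_*$, provided that no constant depends on $k_*$. All functions will be real-valued, and sums in $k$ run over $0\le k<k_*$.

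Let $f\in L^2\cap L^\infty$, $F_k=P_kf$ and $\eta>0$. Define
\begin{equation}\label{eq:stop}
Z_0=F_0,\qquad Z_{k+1}=\begin{cases}F_{k+1}&\text{if }|F_{k+1}-Z_k|>\eta,\\ Z_k&\text{otherwise},\end{cases}\qquad Y_k=F_k-Z_k.
\end{equation}
Then $P_kY_k=Y_k$ and $|Y_k|\le\eta$. At each point either $dZ_k=0$ or $|dZ_k|>\eta$.

In the next two lemmas, $v_0,\dots,v_{k_*}$ are arbitrary integrable functions with
\[
|v_k|\le B,\qquad v_{k_*}=0,\qquad\sum_k\|dv_k\|_1\le L.
\]

\begin{lemma}[Cross terms]\label{lem:box}
Let $C_k=\int v_k\,dF_k\;Q_{k+1}(v_kY_k)$. Then
\[
\sum_k|C_k|\le2\eta(B^3L)^{1/2}\|f\|_2.
\]
\end{lemma}

\begin{proof}
Let $I_k(x)$ and $J_l(y)$ be the intervals over which $P_k$ and $Q_l$ average. Define the box form
\begin{align*}
\mathcal B_{k,l}(v)&=\iint\avg_{x'\in I_k(x)}\ \avg_{y'\in J_l(y)}v(x,y)v(x,y')v(x',y)v(x',y')\,dx\,dy\\
&=\int\avg_{y'\in J_l(y)}\big\|P_k[v(\cdot,y)v(\cdot,y')]\big\|_{L^2(\R)}^2\,dy.
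\end{align*}
The second expression shows that $\mathcal B_{k,l}(v)$ is nonnegative and nondecreasing in $k$. By symmetry it is also nondecreasing in $l$. Changing one of the four factors at a time in the first expression gives
\[
|\mathcal B_{k,l}(v)-\mathcal B_{k,l}(v')|\le4B^3\|v-v'\|_1\qquad\text{if }|v|,|v'|\le B.
\]
By orthogonality and these two facts,
\begin{align*}
b_k&:=\int\avg_{y'\in J_{k+1}(y)}\big\|(P_{k+1}-P_k)[v_k(\cdot,y)v_k(\cdot,y')]\big\|_{L^2(\R)}^2\,dy\\
&=\mathcal B_{k+1,k+1}(v_k)-\mathcal B_{k,k+1}(v_k)\\
&\le\mathcal B_{k+1,k+1}(v_{k+1})-\mathcal B_{k,k}(v_k)+4B^3\|dv_k\|_1.
\end{align*}
Since $v_{k_*}=0$, it follows that $\sum_kb_k\le4B^3L$.

Next, write
\[
C_k=\int\avg_{y'\in J_{k+1}(y)}\int dF_k(x,y)\,Y_k(x,y')\,v_k(x,y)v_k(x,y')\,dx\,dy.
\]
For fixed $y,y'$, the function $dF_k(\cdot,y)Y_k(\cdot,y')$ lies in the range of $P_{k+1}-P_k$, because $P_kY_k=Y_k$. We may therefore apply this projection to $v_k(\cdot,y)v_k(\cdot,y')$ without changing the integral. The Cauchy--Schwarz inequality gives $|C_k|\le\eta\|dF_k\|_2\,b_k^{1/2}$. Now sum in $k$, using $\sum_k\|dF_k\|_2^2\le\|f\|_2^2$.
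\end{proof}

\begin{lemma}[Energy inequality]\label{lem:energy}
We have
\begin{multline*}
\sum_k\|(Q_{k+1}-Q_k)(v_kY_k)\|_2^2\\
\le3\sum_k\int|v_k|\,(Q_{k+1}|v_k|)\,|dZ_k|^2+4\eta(B^3L)^{1/2}\|f\|_2+2\eta^2BL.
\end{multline*}
\end{lemma}

\begin{proof}
Put $\mathcal E_k=\|Q_k(v_kY_k)\|_2^2$. Fix $k$, and abbreviate $Q=Q_{k+1}$ and $v=v_k$. By orthogonality and the identity $Y_k+dF_k=Y_{k+1}+dZ_k$,
\[
\mathcal E_k+\|(Q-Q_k)(vY_k)\|_2^2=\|Q(vY_k)\|_2^2\le\|Q(vY_{k+1})+Q(v\,dZ_k)\|_2^2-2C_k.
\]
We expand the last square and estimate its three terms. The conditional Cauchy--Schwarz inequality gives
\[
\|Q(v\,dZ_k)\|_2^2\le\int(Q|v|)\,Q(|v||dZ_k|^2)=\int|v|(Q|v|)|dZ_k|^2.
\]
Since $|Y_{k+1}|\le\eta$ and $\eta|dZ_k|\le|dZ_k|^2$,
\[
2\Big|\int Q(vY_{k+1})\,Q(v\,dZ_k)\Big|=2\Big|\int Q(vY_{k+1})\,v\,dZ_k\Big|\le2\int|v|(Q|v|)|dZ_k|^2.
\]
Lastly, $Q(v_kY_{k+1})$ and $Q(v_{k+1}Y_{k+1})$ are bounded by $\eta B$, and they differ by at most $\eta\|dv_k\|_1$ in $L^1$. Thus
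\[
\|Q(vY_{k+1})\|_2^2\le\mathcal E_{k+1}+2\eta^2B\|dv_k\|_1.
\]
Sum in $k$, note that $\mathcal E_0=\mathcal E_{k_*}=0$, and apply Lemma~\ref{lem:box}.
\end{proof}

\subsection{Areas over a fixed number of intervals}
For $n\ge1$ let
\[
S_n=\max\sum_{i=1}^n|\A_{f,g}(s_i,t_i)|,
\]
where the maximum is taken pointwise over $0\le s_1\le t_1\le\dots\le s_n\le t_n\le k_*$. Two devices below also appear in \cite{OAI26}: variation is reduced to such a quantity, and the dual function is switched on and off at the selected endpoints.

\begin{prop}\label{prop:count}
Let $|f|,|g|\le1$ and $\|f\|_1,\|g\|_1\le m$. For $0<|E|\le m$ and $\varepsilon>0$,
\[
\int_ES_n\lesssim_\varepsilon\Big(\frac{nm}{|E|}\Big)^\varepsilon|E|.
\]
\end{prop}

\begin{proof}
Let $0<\gamma\le\frac1{10}$, and put
\[
\mu=\frac{|E|}m,\qquad\eta=\Big(\frac\mu n\Big)^2,\qquad\frac1r=\frac12-\gamma,\qquad\frac1\sigma=\frac12+2\gamma.
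\]
We shall bound $\int_ES_n$ by a multiple of $\eta^{-8\gamma}\mu^{-\gamma}|E|$. This suffices, since that quantity is at most $(n/\mu)^{17\gamma}|E|$.

Let $\Phi=V^r(F)+V^r(G)+(\sum_k|dG_k|^2)^{1/2}$. By (T2), $\|\Phi\|_q^q\lesssim m$ for every $q\in(1,\infty)$. So the inequalities of H\"older and Doob give, for each $c\ge1$,
\begin{equation}\label{eq:Phi}
\int\Phi^c\,\big(\one_E+\max_kQ_k\one_E\big)\lesssim m^\gamma|E|^{1-\gamma}=\mu^{-\gamma}|E|.
\end{equation}

Choose maximizing $s_i,t_i$ measurably, and let $c_i$ be the sign of $\A_{f,g}(s_i,t_i)$. With $Y$ and $Z$ as in \eqref{eq:stop},
\begin{equation}\label{eq:three}
\A_{f,g}(s,t)=-Y_s(G_t-G_s)+\sum_{s\le k<t}(Z_k-Z_s)\,dG_k+\sum_{s\le k<t}Y_k\,dG_k.
\end{equation}
We insert this into $S_n=\sum_ic_i\A_{f,g}(s_i,t_i)$ and treat the three terms in turn.

\emph{First term.} It contributes at most $n\eta\Phi\le\Phi$, which is controlled by \eqref{eq:Phi}.

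\emph{Second term.} At each point, $Z_k=F_{\tau(k)}$ for a nondecreasing function $\tau$. Thus $V^r(Z)\le\Phi$. As all jumps of $Z$ exceed $\eta$, their number $\nu$ is at most $\eta^{-r}\Phi^r$. Along any partition $Z$ has at most $\nu$ nonzero increments, so $V^\sigma(Z)\le\nu^{3\gamma}V^r(Z)$ by H\"older's inequality. Using $r\le\frac52$ and $r-2=2\gamma r$, we obtain
\begin{equation}\label{eq:Z}
V^\sigma(Z)\le\eta^{-8\gamma}\Phi^{1+3\gamma r},\qquad\sum_k|dZ_k|^2\le\eta^{2-r}\Phi^r\le\eta^{-8\gamma}\Phi^r.
\end{equation}
Apply Lemma~\ref{lem:sewing} with $\Xi(s,t)=Z_s(G_t-G_s)$, $\vartheta=1/\sigma+1/r>1$, and
\[
\omega(s,t)=\big(V^\sigma(Z;s,t)\,V^r(G;s,t)\big)^{1/\vartheta}.
\]
This $\omega$ is superadditive by H\"older's inequality. We find that the second term contributes to $S_n$ at most a multiple of
\[
\sum_i\omega(s_i,t_i)^\vartheta\le V^\sigma(Z)V^r(G)\le\eta^{-8\gamma}\Phi^{2+3\gamma r}.
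\]
By \eqref{eq:Phi}, its integral over $E$ has the required size.

\emph{Third term.} Its contribution to $\int_ES_n$ is
\[
\sum_k\int w_kY_k\,dG_k,\qquad w_k=\one_E\sum_ic_i\one_{\{s_i\le k<t_i\}}.
\]
Here $|w_k|\le\one_E$, $w_{k_*}=0$ and $\sum_k|dw_k|\le2n\one_E$. Put
\[
U_k=\mu+\max_{0\le j\le k}Q_j\one_E,\qquad v_k=w_kU_k^{-1/2}.
\]
Since $Q_kU_k=U_k$, the function $U_k^{1/2}dG_k$ lies in the range of $Q_{k+1}-Q_k$. Therefore
\begin{equation}\label{eq:CS}
\Big|\sum_k\int w_kY_k\,dG_k\Big|^2\le\Big(\sum_k\|(Q_{k+1}-Q_k)(v_kY_k)\|_2^2\Big)\Big(\sum_k\int U_k|dG_k|^2\Big).
\end{equation}
The second factor is $\lesssim\mu\|g\|_2^2+\mu^{-\gamma}|E|\lesssim\mu^{-\gamma}|E|$, by \eqref{eq:Phi}.

For the first factor we use Lemma~\ref{lem:energy}. The sequence $U_k^{-1/2}$ is positive, nonincreasing, and at most $\mu^{-1/2}$. So we may take $B=\mu^{-1/2}$ and $L=3n\mu^{-1/2}|E|$. Since $\|f\|_2^2\le|E|/\mu$, the last two terms in the lemma are
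\[
\lesssim\big(\eta n^{1/2}\mu^{-3/2}+\eta^2n\mu^{-1}\big)|E|\lesssim|E|
\]
by the choice of $\eta$. Furthermore $Q_{k+1}\one_E\le2^{\alpha_2}Q_k\one_E$, and so
\[
|v_k|\,Q_{k+1}|v_k|\le\one_E\,U_k^{-1}Q_{k+1}\one_E\le2^{\alpha_2}\one_E.
\]
By \eqref{eq:Z} and \eqref{eq:Phi}, the remaining term in the lemma is $\lesssim\eta^{-8\gamma}\mu^{-\gamma}|E|$. Thus both factors in \eqref{eq:CS} are $\lesssim\eta^{-8\gamma}\mu^{-\gamma}|E|$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:area}}\label{sec:finish}
Arrange the numbers $|\A_{f,g}(t_{i-1},t_i)|$ of a partition in decreasing order. The $n$-th of them is at most $S_n/n$. Grouping the ranks dyadically gives
\[
V^\rho(\A_{f,g})\le\sum_{l\ge0}2^{-l(1-1/\rho)}S_{2^l}.
\]
So under the hypotheses of Proposition~\ref{prop:count}, and for $0<\varepsilon<1-1/\rho$,
\begin{equation}\label{eq:varE}
\int_EV^\rho(\A_{f,g})\lesssim(m/|E|)^\varepsilon|E|.
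\end{equation}

By (T1) it remains to prove a weak type bound for $f=\one_{E_1}$ and $g=\one_{E_2}$, where $0<|E_i|<\infty$. Let $E$ be a subset of $\{V^\rho(\A_{f,g})>\lambda\}$ of finite positive measure. Put $z_i=|E_i|/|E|$ and $\tau_i=\min(1,4z_i)$.

On each horizontal line, select the maximal intervals $I_k(x)$, $k\in\Z$, on which the average of $f$ exceeds $\tau_1$. Let $f'$ be obtained from $f$ by averaging over each selected interval. Then $0\le f'\le2^{\alpha_1}\tau_1$ and $\|f'\|_1=|E_1|$. The selected intervals cover a set of measure at most $|E|/4$, which is empty if $\tau_1=1$. Off this set, $P_kf'=P_kf$ for all $k$. Define $g'$ in the same way on vertical lines, using $\tau_2$.

Thus $\A_{f,g}=\A_{f',g'}$ on at least half of $E$. Apply \eqref{eq:varE} to $f'/(2^{\alpha_1}\tau_1)$ and $g'/(2^{\alpha_2}\tau_2)$, with $m=\max(|E|,|E_1|,|E_2|)$. If also $\varepsilon\le\min(1/p_1,1/p_2)$, we obtain
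\[
\lambda\lesssim\tau_1\tau_2\max(1,z_1,z_2)^\varepsilon\lesssim z_1^{1/p_1}z_2^{1/p_2}.
\]
This says that $\lambda|E|^{1/p}\lesssim|E_1|^{1/p_1}|E_2|^{1/p_2}$. Theorem~\ref{thm:area} follows, and with it Theorem~\ref{thm:twist} and the positive part of Theorem~\ref{thm:main}.\qed

\section{Sharpness}\label{sec:sharp}
Suppose that $\mathcal T_N$ is bounded for the exponents \eqref{eq:holder}. We show that $p>\frac12$. To exclude equality as well, we superpose Knapp-type examples so that the supports of their first inputs overlap heavily.

We use a Besicovitch set \cite[Chapter 7]{Fal85}: a compact null set $\mathcal K\subset\R^2$ which contains, for each $\sigma\in[0,1]$, a segment $\{(u,\sigma u+c(\sigma)):|u|\le1\}$. The function $c$ is bounded, and the measure of the $\varepsilon$-neighborhood of $\mathcal K$ tends to $0$ with $\varepsilon$.

Let $\varepsilon>0$ be small and $a=\varepsilon^2$. For integers $0\le i\le1/(3\varepsilon)$ put $\sigma_i=3i\varepsilon$, $t_i=1+\varepsilon\sigma_i$, and
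\[
\ell_i(z)=\sum_{n=1}^N\frac{z_n}{nt_i^{n-1}},\qquad R_i=\{z\in\R^N:|z|\le C_1a,\ |\ell_i(z)|\le C_1a^2\}.
\]
Since $\ell_i\big(((t_i+s)^n-t_i^n)e_n\big)=s+O(s^2)$, we can choose $C_1=C_1(N)$ so that for every $n$,
\begin{equation}\label{eq:knapp}
|z|\le a,\ \ |s+\ell_i(z)|\le a^2\quad\Longrightarrow\quad z+((t_i+s)^n-t_i^n)e_n\in R_i.
\end{equation}
Consider the linearly independent forms
\[
u(z)=\frac1{C_2a}\sum_n\frac{n-1}nz_n,\qquad v(z)=\frac1{C_2a\varepsilon}\sum_n\frac{z_n}n,
\]
where $C_2=NC_1$. By Taylor expansion, $\ell_i(z)=C_2a\varepsilon(v-\sigma_iu)+O(a|z|)$. So on $R_i$ we have $|u|\le1$ and $|v-\sigma_iu|\lesssim\varepsilon$. Now set
\[
x^i=\big(C_2a\varepsilon\,c(\sigma_i)-t_i\big)e_1,\qquad E_n=\bigcup_i(x^i+t_i^ne_n+R_i).
\]
For every $n$ we have $|E_n|\lesssim\varepsilon^{-1}a^{N+1}=\varepsilon a^N$. The set $E_1$ lies in a ball of radius $O(a)$, and $(u,v)$ maps it into the $O(\varepsilon)$-neighborhood of $\mathcal K$. Hence $|E_1|=o(\varepsilon a^N)$ as $\varepsilon\to0$.

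Choose $f_n\in C_c^\infty(\R^N)$ with $f_n\ge\one_{E_n}$ and $\|f_n\|_{p_n}^{p_n}\le2|E_n|$, and with $f_1$ supported in $\{|z|\le\frac14\}$. Since $t_{i+1}-t_i=3a$, the balls $B(x^i,a)$ are disjoint. Their total measure is comparable to $a^N/\varepsilon$. For $x$ in one of them, the integrand of $\mathcal T_N(\f)(x)$ vanishes unless $\frac12\le t\le\frac32$, and is therefore nonnegative. By \eqref{eq:knapp} with $z=x-x^i$ and $t=t_i+s$, it is at least $\frac23$ on an interval of length $2a^2$. The assumed bound now gives
\[
a^2(a^N/\varepsilon)^{1/p}\lesssim\|\mathcal T_N(\f)\|_p\lesssim\prod_n|E_n|^{1/p_n}=o\big((\varepsilon a^N)^{1/p}\big).
\]
Thus $\varepsilon^{4-2/p}\to0$, which forces $p>\frac12$. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
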